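# KPZ Insensitivity in Tandem Queues

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a tandem of symmetric queues with Poisson input, such as processor-sharing queues, the stationary numbers of jobs depend on the service times only through their means. The product form does not say how the traffic leaving the tandem is related to the traffic which entered it.

This paper shows that in a long tandem this relation is insensitive as well. The discipline is any symmetric one, the service times have any phase-type distribution, every queue may carry cross traffic, and the load is fixed. The main result is that the cumulative flow converges to the Kardar–Parisi–Zhang (KPZ) fixed point, with the constants of a tandem of M/M/1 queues running at the leftover rate. Consequently, the arrivals determine the end-to-end virtual delay through $M$ queues up to an error of order $M^{1/3}$. This error has an explicit limit law, which is the Baik–Rains distribution for Poisson input. The proof needs neither exact formulas nor monotonicity for the symmetric queues.

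## I. Introduction

One of the most useful facts about queueing networks is insensitivity. Suppose that the external arrivals are Poisson and every queue uses a symmetric discipline, for instance processor sharing (PS) or preemptive last-come-first-served (LCFS). Then the stationary numbers of jobs are independent and geometric, whatever the service time distributions (Baskett *et al.* [6], Kelly [21]).

The product form describes the network at one instant. Delays involve different queues at different times, and their distribution is sensitive already for a single PS queue. Exact end-to-end results are largely confined to paths without overtaking (see the survey by Boxma and Daduna [9]), which excludes long paths of PS or LCFS queues.

Outside such cases one resorts to bounds. Network calculus (Chang [10]) bounds the *virtual delay*, i.e., the horizontal distance between the cumulative arrival and departure curves. It covers broad classes of traffic and scheduling, but is often loose. Ciucu and Mehri [12] obtained much sharper, polynomial-exponential bounds for FIFO tandems with general arrivals and service times. Their polynomial gains a degree with each bottleneck, so the bounds are suited to a fixed number $M$ of queues. One of the directions they leave open is a flow which competes with other flows, under a scheduling policy, at every queue.

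For large $M$, exact limits are known when the queues are $\cdot/M/1$. Such a tandem is equivalent to the totally asymmetric exclusion process (TASEP). Its fluctuations have order $M^{1/3}$ and follow the Tracy–Widom or Baik–Rains laws (Johansson [20], Ferrari and Spohn [18], Baik, Ferrari and Péché [3]). These laws are marginals of a Markov process, the KPZ fixed point (Matetski, Quastel and Remenik [22]).

Several results go beyond exponential servers. FIFO tandems are last-passage percolation models, for which Bodineau and Martin [7] proved universality in thin geometries; a recent preprint of Bou-Rabee, Yang and Zhang [8] announces strong universality. Balázs, Komjáthy and Seppäläinen [5] obtained the exponent $1/3$ for a class of monotone tandems with state-dependent exponential service. Quastel and Sarkar [23] (see also their corrigendum) introduced a comparison of exclusion processes with TASEP through energy estimates. None of these covers symmetric queues with non-exponential service. Such queues have no last-passage representation, earlier arrivals can delay departures, and the queue lengths are not Markov. To our knowledge even the exponent $1/3$ was open for them.

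The goal of this paper is to prove convergence to the KPZ fixed point for every tandem of symmetric queues with phase-type service and Poisson cross traffic. The input must be Poisson or a perturbation of it with uniformly integrable density. The conclusions concern cumulative flows and virtual delays, rather than the sojourn time of a tagged job.

At a high level, we follow [23] in comparing with exponential servers, but we use none of its results. The product form makes the difference of the two generators a local quadratic form in gradients, as in Varadhan's sector condition [25]. This bounds the discrepancy by a constant, which is not enough. The missing factor comes from the direction of time. A forward prediction is sensitive to the position of a job only where the cumulative profile looks like a valley on many scales. A backward prediction is sensitive only where it looks like a peak. These two sets of configurations are asymptotically disjoint, and we show that the entire perturbation series stays on the first one.

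In the following we state the main result and reduce it to a comparison (§II). We then analyze exponential servers (§III), treat the general case (§IV), and derive explicit limits for the delay (§V). Lastly we discuss extensions and conclude. The Appendix contains three auxiliary proofs.

## II. The Tandem and Its Scaling Limit

### A. Model

Each queue has a unit-rate server and a symmetric discipline $\gamma$. When $j$ jobs are present, the one in position $l$ is served at rate $\gamma(l,j)$, where $\sum_l\gamma(l,j)=1$. An arrival which finds $j-1$ jobs is inserted at position $l$ with probability $\gamma(l,j)$. PS is the case $\gamma(l,j)=1/j$, and preemptive LCFS is the case $\gamma(j,j)=1$.

*Through* jobs visit the queues in order. *Cross* jobs arrive at each queue as an independent Poisson process of rate $\lambda_c\ge0$ and leave after one service. All service requirements are independent and phase-type. The initial law and subgenerator are $(\alpha,Q)$ for through jobs and $(\alpha^c,Q^c)$ for cross jobs, and all phases are reachable. Let $\rho_c<1$ be the cross load.

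We choose the time unit so that the mean through requirement is $1-\rho_c$; the leftover service rate is then one job per unit time. Through jobs arrive at rate $\rho$, and stability means $\rho\in(0,1)$.

The state $\eta_x$ of queue $x$ is the word formed by the phases of its jobs. The loads of the phases are
$$\varrho=-\rho\,\alpha Q^{-1},\qquad \varrho^c=-\lambda_c\,\alpha^c(Q^c)^{-1}.$$
With Poisson input, the stationary law $\mu$ is a product over the queues, and the probability of a word is proportional to the product of the loads of its letters [21, Ch. 3]. The number $n_x$ of through jobs is geometric with parameter $\rho$, i.e., $\mathbb P(n_x=n)=(1-\rho)\rho^n$. Each queue emits a Poisson stream of through jobs.

Stationary tandems of different lengths are therefore consistent, and they define a stationary tandem indexed by $x\in\mathbb Z$. Its law is denoted by $\mathbb P$. The *height* $h_t(x)$ is the cumulative number of through jobs which have left queue $x$, normalized by $h_0(0)=0$ and $h_t(x-1)-h_t(x)=n_x(t)$.

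### B. Main Result

Put $m=\rho/(1-\rho)$, $v=(1-\rho)^2$, and
$$a_N=\Big(\frac{\rho^2N}{1-\rho}\Big)^{1/3},\qquad b_N=2\rho^{1/3}(1-\rho)^{4/3}N^{2/3}.$$
The rescaled profile, with linear interpolation, is
$$\mathfrak h^N_\tau(y)=\frac{\rho\tau N-mx-h_{\tau N}(x)}{a_N},\qquad x=v\tau N+b_Ny .$$
The KPZ fixed point started from $\mathfrak h_0$ is
$$\mathfrak h_\tau(y)=\sup_z\{\mathfrak h_0(z)+\mathcal L(z,0;y,\tau)\},$$
where $\mathcal L$ is an independent directed landscape [14]. Convergence of profiles always refers to the locally uniform topology.

**Theorem 1 (KPZ Insensitivity).** *Let $\vartheta_N$ be uniformly integrable probability densities with respect to $\mathbb P$, each depending on the history of finitely many queues up to a time $t_N=o(N)$. Assume that $\mathfrak h^N_0\Rightarrow\mathfrak h_0$ under $\vartheta_N\mathbb P$. Then, for all $0<\tau_1<\dots<\tau_p$,*
$$(\mathfrak h^N_0,\mathfrak h^N_{\tau_1},\dots,\mathfrak h^N_{\tau_p})\Rightarrow(\mathfrak h_0,\mathfrak h_{\tau_1},\dots,\mathfrak h_{\tau_p})$$
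*under $\vartheta_N\mathbb P$. In particular, for $\vartheta_N=1$ the limit is the KPZ fixed point started from a two-sided Brownian motion of variance 2.*

The discipline, the service distributions and the cross traffic enter only through the choice of the time unit.

We rely on the known exponential case. In a tandem of M/M/1 queues, the points $h_t(x)-x$ are the particles of TASEP. The next statement is the TASEP case of the main theorem of Aggarwal, Corwin and Hegde [1], written for particle positions; for $\rho=1/2$ it is due to [22].

**Theorem 2 (Exponential Servers [1], [22]).** *Consider the two-sided tandem of rate-one exponential servers. If deterministic initial profiles satisfy $\mathfrak h_0^N(y)\le C(1+|y|)$ and converge to a continuous $\mathfrak h_0$, then $\mathfrak h^N_\tau\Rightarrow\mathfrak h_\tau$. For the step profile ($h_0=\infty$ on $x<0$ and $h_0=0$ on $x\ge0$), the limit is $\mathcal L(0,0;\cdot,\tau)$, a rescaled parabolic Airy$_2$ process.*

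### C. Reduction to a Comparison

Let
$$\varepsilon=N^{-1/3},\qquad r=\lceil N^{2/3}\rceil,\qquad \omega=e^{i\xi\varepsilon},$$
with $\xi=\xi_N$ real and bounded. We work in the *window* of queues $-L<x\le L$, where $L=L_N$ may be as large as we please. The window is an open Markovian tandem with heights $h(-L),\dots,h(L)$.

We consider functions of the state which are multiplied by $\omega$ when all heights increase by one. Setting $h(L)=0$ identifies them with elements of $\mathsf H=L^2(\mu)$. Let $\mathcal G$ be the generator of the tandem on $\mathsf H$. For a function $F$ of the heights, let $P_tF$ be its expected value after time $t$ when all servers are exponential with rate one. Constants $c,C$ never depend on $N$, $L$ or $t\in[0,N]$.

**Proposition 3 (Comparison).** *Let $y_j,c_j$ be finitely many integers depending on $N$. Assume that the $y_j/r$ converge to distinct limits and that the $\varepsilon(c_j-my_j)$ converge. Let $F=\omega^{\min_j(h(y_j)+c_j)}$. If $L_N$ grows fast enough, then*
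$$\|e^{N\mathcal G}F-P_NF\|\to0 .$$

*Proof of Theorem 1:* We proceed in two steps.

*Step 1: One time step.* Let $t=t(N)\ge0$ and $N'\sim\theta N$ with $\theta>0$. Suppose that $\vartheta_N$ depends on the history up to time $t$, and that $\mathfrak h^N_{t/N}$ converges in law under $\vartheta_N\mathbb P$. Center a sufficiently large window at $v(t+N')$.

Apply the Markov property at time $t$ and Proposition 3 with $N'$ in place of $N$, truncating $\vartheta_N$ and using Cauchy–Schwarz. For fixed distinct $z_j$ and real $d_j$, the characteristic function of
$$\max_j\{\mathfrak h^N_{(t+N')/N}(z_j)+d_j\}$$
then changes by $o(1)$ if the servers become exponential at time $t$. For large $L$ the boundary of the window does not affect this variable in the exponential system, with probability tending to one.

Under $\mathbb P$ every profile is a centered random walk. Hence the increments are tight, and the linear bound in Theorem 2 holds with a tight constant. Uniform integrability transfers both facts to $\vartheta_N\mathbb P$. Theorem 2, with a Skorokhod representation, identifies the limit law of the above maximum. Varying the $d_j$ gives the joint distribution functions. Thus $\mathfrak h^N_{(t+N')/N}$ converges to the KPZ fixed point run for time $\theta$.

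*Step 2: Iteration.* Step 1 with $\vartheta_N=1$, together with stationarity, gives
$$h_{t+s}(x+\lfloor vs\rfloor)-h_t(x)-(\rho-mv)s=O_{\mathbb P}(s^{1/3}),\qquad s\to\infty, \tag{1}$$
uniformly in $x$ and $t$. We may assume $t_N\to\infty$. Then $\mathfrak h^N_{t_N/N}-\mathfrak h^N_0\to0$ in probability, under $\mathbb P$ and hence under $\vartheta_N\mathbb P$.

Now apply Step 1 successively at the times $t_N,\tau_1N,\dots,\tau_{p-1}N$. Each time, multiply $\vartheta_N$ by an arbitrary positive, bounded, continuous function of the profiles already treated, and normalize. The Markov property of the limit yields joint convergence. ∎

## III. Simplest Case: Exponential Servers

In this section all functions depend on the heights only. For $-L\le x\le L+1$, let $A_xf$ be $f$ evaluated after raising $h(z)$ by one for every $z<x$. Thus $A_x$ adds a job at queue $x$, while $A_{-L}=1$ and $A_{L+1}=\omega$. The difference
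$$D_x=A_{x+1}-A_x$$
is the effect of moving the added job by one queue.

### A. The Backward Tandem

A ring of the clock at $x$ replaces $h(x)$ by $\min\{h(x)+1,h(x-1)\}$. In the *backward tandem*, a nondecreasing profile $g$ holds $\zeta_z=g(z)-g(z-1)$ jobs at queue $z$, and a ring replaces $g(x)$ by $\min\{g(x)+1,g(x+1)\}$. Missing neighbors count as $+\infty$.

The backward tandem has two roles. First, $g=-h$ evolves as a backward tandem when the stationary process is reversed in time. Second, it is dual to the forward one: whether a ring at $x$ is applied to $h$ or to $g$, the new value of $\min(h+g)$ is
$$\min\Big\{\min_{z\ne x}(h+g)(z),\ (h+g)(x)+1\Big\}.$$
Taking $h$ to be a step at $x$, we get
$$g_t(x)=\min_z\{g_0(z)+\ell_t(x,z)\}, \tag{2}$$
where $\ell_t(x,\cdot)$ is independent of $g_0$ and is distributed as the forward profile started from that step.

Let $Z_t(x)$ be the smallest minimizer in (2). Adding a job at $y$ raises $g_0$ on $[y,\infty)$. It therefore raises $g_t(x)$ exactly when $Z_t(x)\ge y$.

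**Lemma 4 (Location of Minimizers).** *In the two-sided backward tandem, let the increments of $g_0$ be i.i.d. geometric with a parameter in $[\rho e^{-\varepsilon},\rho e^{\varepsilon}]$. Then, for $t\le N$,*
$$\mathbb P(|Z_t(x)-x-vt|\ge d)\le Ce^{-cd/r}.$$

The proof is in Appendix A.

### B. Forward Gradients

Let $g_0(0)=0$, and let $g_0$ have independent geometric increments, with parameter $\rho e^{\varepsilon}$ for $z>0$ and $\rho e^{-\varepsilon}$ for $z\le0$. For a functional $\phi$ with $|\phi|\le C$, define
$$F(h)=\mathbb E\big[\phi(g_0)\,\omega^{\min(h+g_0)}\big],\qquad u_t=P_tF=\mathbb E\big[\phi(g_0)\,\omega^{\min(h+g_t)}\big]. \tag{3}$$
Let $\mathcal M$ be the set of minimizers of $h+g_t$, and let $p_x(n)=\mathbb P(x\in\mathcal M\mid n)$. The function $p_x$ is nondecreasing in $n_z$ for $z\le x$, and nonincreasing in $n_z$ for $z>x$.

Raising $h$ by one on a set $S$ raises the minimum exactly when $\mathcal M\subset S$. Write $D_S=\prod_{x\in S}D_x$, and let $e_x$ denote one job at queue $x$, with $e_{-L}=0$. Inclusion–exclusion gives, for nonempty $S$,
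$$|D_Su_t(n)|\le C\varepsilon\,\mathbb P\Big(\mathcal M=S\ \Big|\ n+\sum_{x\in S}e_x\Big). \tag{4}$$

We first dispose of the boundary. The dual used in (3) has clock rate $\rho$ at $-L$ and rate 1 at $L$. We also need the two-sided version of $g_t$, and the *open* version, which has rate 1 at $-L$ and rate $\rho$ at $L$. Fix $N$ and drive all three by the same interior clocks.

Disagreements spread at bounded speed. Moreover $g_t\ge g_0$, the value $g_t(0)$ is bounded by a Poisson variable, and $h+g_0$ has a positive drift away from the origin. Hence, except with probability exponentially small in $L$, the three versions agree on $[-L/2,L/2]$ up to time $N$, and $(h+g_t)(x)-(h+g_t)(0)\ge c_N|x|$ for all $|x|\ge L/4$. We take $L_N$ so large that switching between versions, or discarding $|x|\ge L/4$, changes the sums in the next lemma by at most $N^{-2}$.

**Lemma 5 (Forward Gradients).** *The following hold uniformly in $t\le N$.*

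*(a) $\sum_x\mathbb Ep_x^2\le C\varepsilon$, and hence $\sum_x\|D_xu_t\|^2\le C/N$.*

*(b) For each fixed $w$,*
$$\lim_{K\to\infty}\limsup_{N\to\infty}\ \sup_t\ \varepsilon^{-1}\sum_x\mathbb E\Big[p_x^2;\ \max_{|z-x|\le w}n_z>K\Big]=0 .$$

*(c) The sum of $\|D_Su_t\|^2$ over all $S$ with $|S|\le3$ and $\operatorname{diam}S>R\ge2$ is at most $CN^{-1}(R^{-1/2}+\varepsilon)$.*

*Proof:* *Step 1: Near-minimizers.* Put $f=h+g_t$ and $\Gamma_x=e^{-\varepsilon(f(x)-\min f)}$. We claim that
$$\mathbb E\Gamma_x\le Ce^{-c|x+vt|/r}. \tag{5}$$
Suppose that $d=x+vt\ge2$, and let $x'=x-\lfloor d/2\rfloor$. Couple $g_0$ with a profile $g_0^+\le g_0$ which has parameter $\rho e^\varepsilon$ everywhere and equals $g_0$ on $z\ge0$.

By Lemma 4, except with probability $Ce^{-cd/r}$, the minimizers for $g_t^+(x)$ and $g_t^+(x')$ are nonnegative. In that case $g_t=g_t^+$ at both points, and $\Gamma_x\le e^{-\varepsilon(f^+(x)-f^+(x'))/2}$ with $f^+=h+g_t^+$. The increments of $f^+$ are i.i.d. by stationarity. Each contributes the factor
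$$\frac{(1-\rho e^\varepsilon)(1-\rho)}{(1-\rho e^{\varepsilon/2})^2}\le e^{-c\varepsilon^2}$$
to the expectation. This proves (5) for $d\ge2$. The case $d\le-2$ is symmetric, and the remaining case is trivial.

*Step 2: The law of $g_t$ varies slowly.* Define the distance
$$\mathrm d(\zeta,\tilde\zeta)=\max_I\Big|\sum_{z\in I}(\zeta_z-\tilde\zeta_z)\Big|,$$
where $I$ ranges over intervals. The dynamics is monotone and commutes with adding constants to the heights, so common clocks never increase $\mathrm d$.

Let $\varphi_t$ be the density of the increments of $g_t$, in the open version, relative to the stationary i.i.d. geometric($\rho$) law. By time reversal, $\varphi_t(\zeta)$ is the expectation of $\varphi_0$ after running the forward tandem from $\zeta$ for time $t$. Since $\log\varphi_0$ is $2\varepsilon$-Lipschitz for $\mathrm d$, so is $\log\varphi_t$. Also, $\log\Gamma_x$ is $\varepsilon$-Lipschitz in each of $n$ and $\zeta$.

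*Step 3: Decoupling.* Let $g_t'$ be an independent copy of $g_t$, with increments $\zeta'$, and let $\mathcal M'$ be the set of minimizers of $h+g'_t$. Then $\mathbb Ep_x^2=\mathbb P(x\in\mathcal M\cap\mathcal M')$.

Write $\mathbb E_0$ for the law under which all $n_z,\zeta_z,\zeta'_z$ are independent geometric($\rho$). For an interval $I$, let $O_I$ be the largest absolute centered sum of one of the three sequences over a subinterval of $I$.

Let $\Phi$ be $\varphi_t(\zeta)\varphi_t(\zeta')$ times one or two of the $\Gamma$'s. Take at most four disjoint intervals $I_j$ of length at most $r$, and events $\mathcal C_j$ depending on the variables in $I_j$. Resample those variables, and mark the new quantities with a tilde. Step 2 gives
$$\Phi\, e^{-C\varepsilon\sum_j\tilde O_{I_j}}\le\tilde\Phi\,e^{C\varepsilon\sum_jO_{I_j}}.$$
Multiply by the indicators of the $\mathcal C_j$ and take expectations. Since $\varepsilon\,\mathbb E_0O_{I_j}\le C$, we obtain
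$$\mathbb E_0\Big[\Phi;\bigcap_j\mathcal C_j\Big]\le C\,\mathbb E_0[\Phi]\prod_j\mathbb E_0\big[e^{C\varepsilon O_{I_j}};\mathcal C_j\big]. \tag{6}$$

*Step 4: Persistence.* If $x\in\mathcal M\cap\mathcal M'$, then $\Gamma_x=1$. Furthermore, on each side of $x$ the increments of $(h+g_t,h+g_t')$, summed outward from $x$, stay in the nonnegative quadrant. Let $\mathcal C_I$ be this event for an interval $I$ of $l\le r$ sites adjacent to $x$. Appendix B shows that, for every fixed $C_1$ and all large $N$,
$$\mathbb E_0\big[e^{C_1\varepsilon O_I};\mathcal C_I\big]\le Cl^{-3/4}. \tag{7}$$
Two intervals of length $r$ give $\mathbb Ep_x^2\le Cr^{-3/2}\mathbb E\Gamma_x$. Now (5) and (4) prove (a).

Appendix B also shows that $\limsup_r r^{3/4}\mathbb P_0(\mathcal C_I\cap\mathcal B_K)\to0$ as $K\to\infty$. Here $|I|=r$, and $\mathcal B_K$ is the event that $n_z>K$ at one of the $w+1$ sites of $I$ nearest to $x$. Cauchy–Schwarz, (6) and (7) then prove (b).

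By (4), the sum in (c) is at most $C\varepsilon^2\sum_{y-x>R}\mathbb P(x,y\in\mathcal M\cap\mathcal M')$. Use two outer intervals of length $r$ and two inner ones of length $l=\min\{\lfloor(y-x)/2\rfloor,r\}$. Each probability is then at most $Cr^{-3/2}l^{-3/2}\mathbb E[\Gamma_x\Gamma_y]$.

By (5), the pairs with $y-x\le2r$ contribute at most $Cr^{-1/2}R^{-1/2}$. The others contribute at most $Cr^{-3}\big(\sum_x(\mathbb E\Gamma_x)^{1/2}\big)^2\le C/r$. This proves (c). ∎

### C. Backward Gradients

Run the open backward tandem from $g_0=-h$, and define
$$\Delta_t(n,y)=\sum_x\mathbb P(Z_t(x)=y\mid n),\qquad \bar\Delta_s=\frac1s\int_0^s\Delta_\sigma\,d\sigma .$$
By (2), $\Delta_t(\cdot,y)$ is nonincreasing in $n_z$ for $z\le y$ and nondecreasing in $n_z$ for $z>y$. This is *opposite* to the monotonicity of $p_y$.

**Lemma 6 (Backward Gradients).** *(a) For every function $f$ of the heights, with $0/0=0$,*
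$$\sum_y\mathbb E\Big[\frac{|D_yP_t^*f|^2}{\Delta_t(\cdot,y)}\Big]\le\sum_x\|D_xf\|^2 .$$

*(b) For every $\delta>0$,*
$$\lim_{s\to\infty}\limsup_{L\to\infty}\max_{|y|\le L/2}\mu\big(\bar\Delta_s(\cdot,y)>\delta\big)=0 .$$

*Proof:* The adjoint $P_t^*$ is the semigroup of the reversed heights. Run them with no added job, with a job added at $y$, and with a job added at $y+1$, all on the same clocks. At time $t$, the last two profiles differ exactly on the interval $\{x:Z_t(x)=y\}$. Telescoping over this interval gives
$$D_yP_t^*f=\mathbb E\Big[\sum_{x:Z_t(x)=y}(D_xf)(-g_t)\ \Big|\ n\Big].$$
Apply Cauchy–Schwarz and sum over $y$. The intervals partition the window and the reversed process is stationary, so (a) follows.

For (b), finite speed of propagation lets us use the two-sided tandem and $y=0$. Let $\mathcal B$ be an event determined by $n$. By translation invariance, $\mathbb E[\Delta_t(\cdot,0);\mathcal B]$ is the probability that $n$, seen from $Z_t(0)$, lies in $\mathcal B$.

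Take $t=\theta s$ with $\theta\in(0,1]$, and rescale as in §II-B with $N=s$. By Donsker's theorem and Theorem 2, the two terms in (2) converge, after centering and a change of sign, to a Brownian motion $\mathsf B$ of variance 2 and to an independent $\mathcal L(0,0;\cdot,\theta)$. By Lemma 4 the rescaled $Z_t(0)$ is tight. Its subsequential limits are therefore maximizers $Y$ of the sum.

On compact intervals, the increments of $\mathcal L(0,0;\cdot,\theta)$ are absolutely continuous with respect to those of a Brownian motion $\mathsf B'$ of variance 2 (Corwin and Hammond [13]). Consider the statistic
$$\Sigma_J(f,y)=\frac1J\sum_{j=1}^J2^{j/2}\big(f(y+2^{-j})-f(y)\big).$$
For a Brownian motion at a fixed point it tends to 0, by the ergodic theorem for scaling.

Let $Y$ maximize $\mathsf B+\mathsf B'$ on a compact interval. The process $\mathsf B-\mathsf B'$ is independent of $Y$, so $\Sigma_J(\mathsf B-\mathsf B',Y)\to0$. After its maximum, $\mathsf B+\mathsf B'$ is a negative multiple of a meander, which is locally absolutely continuous with respect to a Bessel-3 process [16], [19]. Hence $\Sigma_J(\mathsf B+\mathsf B',Y)\to-2c_*$ for a constant $c_*>0$. It follows that $\Sigma_J(\mathsf B,Y)\to-c_*$ almost surely. Absolute continuity transfers this to the maximizer of $\mathsf B+\mathcal L(0,0;\cdot,\theta)$.

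Let $\mathcal B$ be the event that $|\Sigma_J|\le c_*/2$ for the rescaled initial profile at the origin; it does not depend on $\theta$. Let $s\to\infty$ and then $J\to\infty$. We have shown that $\mu(\mathcal B)\to1$ and that $\mathbb E[\Delta_{\theta s};\mathcal B]\to0$ for every $\theta$. These expectations are at most 1, so Fatou's lemma gives $\mathbb E[\bar\Delta_s;\mathcal B]\to0$. Markov's inequality completes the proof. ∎

## IV. General Case: Symmetric Queues

### A. The Generator as a Local Perturbation

We call the information in $\eta_x$ beyond $n_x$ the *mark* of queue $x$. Let $\Pi$ be conditional expectation given $n$.

A *field* is a vector $k=(k_x)_{-L\le x\le L}$ with $k_x\in\mathsf H^2$. An operator $B=(B_{x,x'})$ on fields, depending on $N$, is *local* if for some fixed $w\ge1$:

- $B_{x,x'}=0$ for $|x-x'|>w$;
- the entries of $B_{x,x'}$ act only on the queues in $W_x=[x-w,x+w]$;
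- after translation to the origin, these entries lie in a bounded subset of a fixed finite-dimensional space of operators.

**Lemma 7 (Reference Dynamics).** *There are bounded single-queue operators $A$ and $\Lambda\ge0$ with the properties below. Here $A_x,\Lambda_x$ are their copies at queue $x$, with $A_{-L}=1$, $A_{L+1}=\omega$, $\Lambda_{-L}=0$, and*
$$D_x=A_{x+1}-A_x,\qquad\nabla_xf=\big(\sqrt{\rho/2}\,D_xf,\ \Lambda_x^{1/2}f\big),\qquad\mathcal G_0=\sum_x(\rho A_x^*D_x-\Lambda_x).$$

*(a) $A$ is a Markov kernel which increases $n$ by one and commutes with $\Pi$. The operator $\Lambda$ preserves $n$, and $\Lambda\Pi=0$.*

*(b) $\mathcal G_0$ generates a Markov process whose heights are those of the M/M/1 tandem. Given the path of the heights, the marks of different queues evolve independently and preserve their conditional equilibrium. While $n_x=0$, the mark of queue $x$ is resampled from that equilibrium at rate one.*

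*(c) $\mathcal G=\mathcal G_0+\nabla^*\Theta\nabla$ for a local operator $\Theta$. Moreover,*
$$-\operatorname{Re}\langle f,\mathcal G_0f\rangle=\|\nabla f\|^2,\qquad-\operatorname{Re}\langle f,\mathcal Gf\rangle\ge c\|\nabla f\|^2 .$$

The proof, in Appendix C, is the only place where the structure of symmetric queues is used. From now on $P_t=e^{t\mathcal G_0}$, which extends the earlier notation.

For a time-dependent field, put $[\![k]\!]^2=\int_0^N\|k_t\|^2dt$ and define
$$(\mathcal Sk)_t=\int_0^tP_\sigma\nabla^*k_{t-\sigma}\,d\sigma,\qquad Tk=\nabla\mathcal Sk .$$
The energy identity
$$\tfrac12\|(\mathcal Sk)_N\|^2+[\![Tk]\!]^2=\operatorname{Re}\int_0^N\langle (Tk)_t,k_t\rangle\,dt$$
gives $\|T\|\le1$ and $\|(\mathcal Sk)_N\|\le[\![k]\!]$.

Let $T_s$ be defined like $T$, with the extra factor $(1-\sigma/s)_+$ in the integral. The function $(1-|\sigma|/s)_+$ is a characteristic function. Hence $T_s$ is an average of conjugates of $T$ by the unitary multipliers $e^{i\lambda t}$, and $\|T_s\|\le1$.

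### B. Fields Generated by the Forward Gradient

Fix $u$ as in (3). A *local field* is a sequence, indexed by $N$, of the form $k_t=B\nabla u_t$ with $B$ local. By Lemma 5(a) it satisfies $\|k_t\|^2\le C/N$. Let $\mathcal O$ be the closure of the local fields in the seminorm $\limsup_N[\![k]\!]$. Local operators preserve $\mathcal O$, and our aim is to show that $T$ does too.

Let $\chi_K$ be the indicator that $n_z\le K$ throughout $W_x$. A local field is *elementary* if $B_{x,x'}=\chi_KB_{x,x'}\chi_K$ for some fixed $K$, and $B_{x,x'}=0$ for $|x|>L/2$.

**Lemma 8 (Elementary Fields).** *Elementary fields are dense in $\mathcal O$. Let $k$ be elementary, and let $\Psi_x(n)\ge0$ be nonincreasing in $n_z$ for $z<x-w$ and nondecreasing in $n_z$ for $z>x+w$. Then*
$$\sum_x\mathbb E\big[|k_{t,x}|^2\Psi_x\big]\le\frac CN\max_{|x|\le L/2}\mathbb E\Psi_x . \tag{8}$$

*Proof:* The sites $|x|>L/2$ are negligible by our choice of $L$. By (4) and Lemma 5(b), replacing $B_{x,x'}$ by $B_{x,x'}\chi_K$ costs arbitrarily little. The functions $\nabla_{x'}u_t$ do not depend on marks, and the mark-free functions on $W_x$ supported on $\{\chi_K=1\}$ form a finite-dimensional space. On this space $(1-\chi_{K'})B_{x,x'}\to0$ uniformly as $K'\to\infty$. This proves density.

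An elementary $k_{t,x}$ is a sum of boundedly many terms $\psi(\eta_{W_x})\,D_{x'}u_t(\nu,n_{W_x^c})$. Here $\nu$ is a fixed vector of queue lengths on $W_x$, and $\psi$ has bounded norm and is supported on $\{\chi_K=1\}$. By (4), the second factor is at most $C\varepsilon p_{x'}(\nu+e_{x'},n_{W_x^c})$.

For fixed $\eta_{W_x}$, this bound and $\Psi_x$ are oppositely monotone in each of the independent variables outside $W_x$. Apply Harris' inequality. Each of the finitely many vectors of queue lengths involved has probability bounded below, so
$$\mathbb E\big[|k_{t,x}|^2\Psi_x\big]\le C\varepsilon^2\,\mathbb E\Psi_x\sum_{x'\in W_x}\mathbb Ep_{x'}^2 .$$
Lemma 5(a) gives (8). ∎

**Lemma 9 (Short Times).** *For each fixed $s$, $T_s\mathcal O\subset\mathcal O$.*

*Proof:* *Step 1: If $k=B\nabla u$ is local, then $\nabla\nabla^*k\in\mathcal O$.* Write $\nabla^*k=\sum_x\nabla_x^*Y_xu$, with $Y_x=\sum_{x'}B_{x,x'}\nabla_{x'}$. In $\nabla_y\nabla^*k$, the terms with $|x-y|\le R$ form a local field. For large $R$, the operator $\nabla_y$ commutes with the other terms, whose sum is therefore
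$$\sum_{|x-y|>R}\nabla_x^*Y_x f,\qquad f=\nabla_yu .$$

Expand the squared norm of this sum. The pairs $x,z$ with $|x-z|\le2w+4$ contribute at most $C\sum_x\|Y_xf\|^2$. For the other pairs, operators at different queues commute, so
$$|\langle\nabla_x^*Y_xf,\nabla_z^*Y_zf\rangle|\le\|Y_x\nabla_zf\|\,\|Y_z\nabla_xf\| .$$
Since $u$ is mark-free, summing over $y$ gives at most $C\sum_S\|D_Su_t\|^2$, with $|S|\in\{2,3\}$ and $\operatorname{diam}S>R-w$. By Lemma 5(c), the remainder tends to zero in the seminorm as $R\to\infty$.

*Step 2: Propagation.* Each summand of $\mathcal G_0$ is an operator on the queues $x,x+1$ applied to $\nabla_x$. Hence
$$\nabla\mathcal G_0=\vec{\mathcal G}\,\nabla,\qquad\vec{\mathcal G}=\mathcal G_0+B_0,$$
where $\mathcal G_0$ acts componentwise and $B_0$ is local. Define the semigroup
$$(S_\sigma k)_t=1_{\{t\ge\sigma\}}\,e^{\sigma\vec{\mathcal G}}k_{t-\sigma},$$
which satisfies $\|S_\sigma\|\le e^{C\sigma}$. For a local $k=B\nabla u$ and $t\ge\sigma$,
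$$(S_\sigma k)_t=e^{\sigma\vec{\mathcal G}}Be^{-\sigma\vec{\mathcal G}}\,\nabla u_t=\sum_{j\ge0}\frac{\sigma^j}{j!}\big(\operatorname{ad}_{\vec{\mathcal G}}^jB\big)\nabla u_t .$$

We bound this series as in Araki [2], using the norm $\sum_i\max_x\|B_{x,x+i}\|$. A commutator with $\vec{\mathcal G}$ turns a local operator of range $w$ into one of range at most $w+C$, and multiplies the norm by at most $C(w+1)$. The series therefore converges uniformly in $N$ for $\sigma\le\sigma_0$, with $\sigma_0>0$ independent of $w$. The interval $t<\sigma$ contributes $O(N^{-1/2})$ to the norm.

Thus $S_\sigma$ preserves $\mathcal O$, first for $\sigma\le\sigma_0$ and then for all $\sigma$. The series also shows, by density, that for every $k\in\mathcal O$
$$\lim_{\delta\to0}\limsup_N\sup_{\sigma\le\delta}[\![S_\sigma k-k]\!]=0 .$$
For local $k$, the integral
$$T_sk=\int_0^s(1-\sigma/s)\,S_\sigma\nabla\nabla^*k\,d\sigma$$
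is consequently a limit of Riemann sums in $\mathcal O$. Since $\|T_s\|\le1$, the lemma follows. ∎

The next lemma is the key step.

**Lemma 10 (Long Times).** *For every $k\in\mathcal O$,*
$$\lim_{s\to\infty}\limsup_{N\to\infty}[\![(T-T_s)k]\!]=0,\qquad\lim_{N\to\infty}\|(\mathcal Sk)_N\|=0 .$$

*Proof:* By boundedness we may assume that $k$ is elementary. Let $\Pi_0$ apply $\Pi$ to the first component of each $k_x$ and set the second to zero. It preserves elementary fields, because $k_x$ depends on marks only in $W_x$. Since $\nabla\Pi=\Pi_0\nabla$ and $\Pi$ commutes with $P_t$, the projection $\Pi_0$ commutes with $T$ and $T_s$. There are two cases.

*Case 1: $\Pi_0k=k$.* Take a test field $k'=\Pi_0k'$ with $[\![k']\!]=1$. Set
$$f_t=\int_t^NP^*_{t'-t}\nabla^*k'_{t'}\,dt',$$
with $f_t=0$ for $t>N$. Then $\nabla f=T^*k'$. Since $\min\{\sigma'/s,1\}=s^{-1}\int_0^s1_{\{\sigma\le\sigma'\}}d\sigma$, the field $\Xi=(T-T_s)^*k'$ equals
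$$\Xi_t=\frac1s\int_0^s\nabla P_\sigma^*f_{t+\sigma}\,d\sigma . \tag{9}$$
Lemma 6(a) and Cauchy–Schwarz give $[\![\Xi/\sqrt{\bar\Delta_s}]\!]\le[\![\nabla f]\!]\le1$. Also $[\![\Xi]\!]\le2$. Splitting according to whether $\bar\Delta_s\le\delta$, we obtain
$$\Big|\int_0^N\langle\Xi_t,k_t\rangle\,dt\Big|\le\sqrt\delta\,[\![k]\!]+2\,[\![1_{\{\bar\Delta_s>\delta\}}k]\!] . \tag{10}$$
The indicator has the monotonicity required in (8). By Lemma 6(b), the last term vanishes as $N\to\infty$ and then $s\to\infty$. The bound is uniform in $k'$ and $\delta$ is arbitrary, which proves the first limit.

For the second limit, take a mark-free $f_N$ of norm one and let $f_t=P^*_{N-t}f_N$. Then $[\![\nabla f]\!]\le1$ and
$$\langle f_N,(\mathcal Sk)_N\rangle=\int_0^N\langle\nabla f_t,k_t\rangle\,dt .$$
For $t\le N-s$, the field $\nabla f_t$ equals the right side of (9), so the bound in (10) applies. The last $s$ time units contribute $O(\sqrt{s/N})$.

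*Case 2: $\Pi_0k=0$.* Put $\psi_x=\nabla_x^*k_{t,x}$. Then $\Pi\psi_x=0$, and $(\psi_x)$ is again a component of an elementary field. Let $\mathcal V$ be the event that every mark in $W_x$ is resampled during $[0,\sigma]$.

Condition on the initial state, the path of the heights and the resampling times. On $\mathcal V$, the final marks in $W_x$ are in conditional equilibrium, so $\mathcal V$ contributes nothing to $P_\sigma\psi_x$. Jensen's inequality and stationarity give
$$\|P_\sigma\psi_x\|^2\le\mathbb E\big[|\psi_x|^2\Psi_x\big],\qquad\Psi_x(n)=\mathbb P(\mathcal V^c\mid n(\sigma)=n).$$

In reversed time the jobs move to the left. Hence $\Psi_x$ does not depend on the queues to the left of $W_x$, and it is nondecreasing in the others. A stationary M/M/1 queue is idle for at least $(1-\rho)\sigma/2$ time units in $[0,\sigma]$, except with exponentially small probability. Thus $\mathbb E\Psi_x\le Ce^{-c\sigma}$.

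The function $P_\sigma\psi_x$ depends on the initial marks only in $W_x$, and it has zero mean given $n$. Two such functions with disjoint windows are orthogonal. By (8),
$$\|P_\sigma\nabla^*k_t\|\le Ce^{-c\sigma}N^{-1/2}.$$
This gives $\|(\mathcal Sk)_N\|\le CN^{-1/2}$.

Finally, $(T-T_s)k=\nabla f$, where $f_t=\int_0^t\min\{\sigma/s,1\}P_\sigma\nabla^*k_{t-\sigma}\,d\sigma$. This function solves
$$\partial_tf_t=\mathcal G_0f_t+\frac1s\int_0^{\min\{s,t\}}P_\sigma\nabla^*k_{t-\sigma}\,d\sigma,\qquad f_0=0 .$$
Both $f_t$ and the source term have norm at most $C/(s\sqrt N)$. The energy identity yields $[\![\nabla f]\!]\le C/s$. ∎

### C. Proof of Proposition 3

*Step 1: The functions (3).* Lemmas 9 and 10 imply that $T\mathcal O\subset\mathcal O$. For $z\in[0,1]$, let $T^{[z]}$ be defined like $T$ from the generator $\mathcal G_0+z\nabla^*\Theta\nabla$. By Lemma 7(c) and the energy estimate, $\sup_z\|T^{[z]}\|\le C$. Duhamel's formula gives
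$$T^{[z']}=\sum_{j\ge0}\big((z'-z)T^{[z]}\Theta\big)^jT^{[z]}$$
whenever $|z'-z|$ is below a constant independent of $N$. After finitely many such steps, we find that $T^{[1]}\mathcal O\subset\mathcal O$.

Let $\tilde u_t=e^{t\mathcal G}F$. Two more applications of Duhamel's formula give
$$\nabla\tilde u=\nabla u+T^{[1]}\Theta\nabla u\in\mathcal O,\qquad\tilde u-u=\mathcal S(\Theta\nabla\tilde u).$$
By Lemma 10, $\|\tilde u_N-u_N\|\to0$.

*Step 2: Approximation.* We condition the random profile $g_0$ to have narrow valleys at the $y_j$; a related device appears in [1]. Put
$$\bar c_j=\varepsilon(c_j-my_j),\qquad\bar g(z)=\varepsilon\big(g_0(z)-g_0(y_1)+c_1-mz\big).$$
For small $\delta>0$, let $\mathcal T$ be the event that

- $\bar g(y_j)\le\bar c_j+\delta$ for each $j$;
- $\bar g(z)\ge\bar c_j-\delta$ whenever $|z-y_j|\le\delta r$;
- $\bar g(z)\ge\delta^{-1}+c_0|z|/r$ for all other $z$.

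Here $c_0=\rho/(2(1-\rho)^2)$ is half the limiting outward drift of $\bar g$ on the scale $r$. By Donsker's theorem, the full support of Brownian motion, and a maximal inequality for large $|z|/r$, we have $\liminf_N\mathbb P(\mathcal T)>0$.

Take $\phi=1_{\mathcal T}\,\omega^{c_1-g_0(y_1)}/\mathbb P(\mathcal T)$ in (3), and call the resulting function $F_\delta$. Under $\mu$, the process $\varepsilon(h(z)-h(0)+mz)$ is a rescaled centered random walk. As $N\to\infty$ and then $\delta\to0$, with probability tending to one, it varies by at most $\delta^{1/4}$ on each interval $|z-y_j|\le\delta r$, and its absolute value is at most $(2\delta)^{-1}+c_0|z|/r$ everywhere. For such $h$ we have $|F_\delta-F|\le C\delta^{1/4}$.

Hence $\lim_{\delta\to0}\limsup_N\|F_\delta-F\|=0$. Both semigroups are contractions, so Step 1 completes the proof. ∎

## V. Explicit Limits for the Delay

Consider the queues $1,\dots,M$. Number the through jobs in order of arrival, so that job 1 is the first to arrive after time 0. The *virtual departure time* of job $k$ is
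$$\tau_k=\inf\{t:h_t(M)\ge k\}.$$
The virtual delay is $\tau_k$ minus the arrival time of job $k$. It is the sojourn time when jobs do not overtake.

Put $N=M/v$ and $k_M=\lceil\rho^2N\rceil$, and define the rescaled input
$$\mathfrak a^N(y)=\frac{\rho t-h_t(0)}{a_N},\qquad t=-b_Ny/v .$$

**Corollary 11 (End-to-End Delay).** *Let the law of the input have a uniformly integrable density relative to the Poisson law, depending on the arrivals in $[-t_N,t_N]$ with $t_N=o(N)$. If $\mathfrak a^N\Rightarrow\mathfrak a$, then*
$$\frac{(1-\rho)\rho^{1/3}}{M^{1/3}}\Big(\tau_{k_M}-\frac M{(1-\rho)^2}\Big)\Rightarrow\sup_y\{\mathfrak a(y)+\mathcal A_2(y)-y^2\},$$
*where $\mathcal A_2$ is an Airy$_2$ process independent of $\mathfrak a$. For Poisson input, the limit has the Baik–Rains distribution.*

*Proof:* By (1), with $s=b_N|y|/v$, and by tightness, $\mathfrak a^N-\mathfrak h^N_0\to0$ in probability. Since $\rho N-mM=\rho^2N$, Theorem 1 shows that $(\rho^2N-h_N(M))/a_N$ converges to the stated supremum.

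Under $\mathbb P$ the output is Poisson, so $h_{N+s}(M)-h_N(M)=\rho s+o_{\mathbb P}(a_N)$ for $s=O(a_N)$. Uniform integrability preserves this estimate. Hence $\rho(\tau_{k_M}-N)/a_N$ has the same limit, and $\rho/a_N$ is the stated prefactor. For Brownian $\mathfrak a$, the supremum has the Baik–Rains law [4], [11]. ∎

For Poisson input, the arrival time of job $k_M$ fluctuates on the scale $\sqrt M$. The corollary shows that this accounts for all of the virtual delay's fluctuation on that scale. The service times, the scheduling and the cross traffic contribute only on the scale $M^{1/3}$.

A non-Poisson example is regulated traffic. Condition the input on $|\mathfrak a^N(y)|\le\delta$ for $|y|\le1/\delta$; this gives a bounded density. Letting $\delta\to0$ after $M\to\infty$, the limit becomes $\sup_y\{\mathcal A_2(y)-y^2\}$, which is $2^{-2/3}$ times a GOE Tracy–Widom variable [22].

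## VI. Extensions and Open Problems

### A. Heterogeneous Tandems

The queues need not be identical. Their disciplines, service laws and cross traffic may be taken in any order from a finite list, provided that all have the same leftover rate. Lemma 7 is proved queue by queue, and our definition of a local operator allows finitely many types. The proofs are therefore unchanged.

### B. Open Problems

The phase-type assumption makes the generators of single queues bounded and their Dirichlet forms comparable. Phase-type laws are dense, but our constants are not uniform over them. Arbitrary service distributions, and in particular deterministic ones, remain open.

A renewal input with a different variance has no uniformly integrable density relative to the Poisson law. We expect Corollary 11 to hold for such inputs, but we have not proved it.

Finally, the proof gives no rate of convergence. A rate would be a first step towards non-asymptotic delay bounds, in the spirit of [12], which are sharp in $M$.

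## VII. Conclusions

This paper extends insensitivity from the stationary queue lengths to the time-dependent fluctuations of a long tandem. On the KPZ scale, symmetric queues with phase-type service and cross traffic behave like exponential servers running at the leftover rate. The reason is that the discrepancy between the two systems is carried by configurations which a backward prediction asymptotically ignores.

## References

[1] A. Aggarwal, I. Corwin, M. Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.

[2] H. Araki. Gibbs states of a one dimensional quantum lattice. *Comm. Math. Phys.* 14, 1969.

[3] J. Baik, P. L. Ferrari, S. Péché. Limit process of stationary TASEP near the characteristic line. *Comm. Pure Appl. Math.* 63, 2010.

[4] J. Baik, E. M. Rains. Limiting distributions for a polynuclear growth model with external sources. *J. Stat. Phys.* 100, 2000.

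[5] M. Balázs, J. Komjáthy, T. Seppäläinen. Microscopic concavity and fluctuation bounds in a class of deposition processes. *Ann. Inst. H. Poincaré Probab. Statist.* 48, 2012.

[6] F. Baskett, K. M. Chandy, R. R. Muntz, F. G. Palacios. Open, closed, and mixed networks of queues with different classes of customers. *J. ACM* 22, 1975.

[7] T. Bodineau, J. Martin. A universality property for last-passage percolation paths close to the axis. *Electron. Commun. Probab.* 10, 2005.

[8] A. Bou-Rabee, Z. Yang, L. Zhang. Strong KPZ universality for the last-passage percolation. Preprint, 2026.

[9] O. J. Boxma, H. Daduna. Sojourn times in queueing networks. In *Stochastic Analysis of Computer and Communication Systems*, North-Holland, 1990.

[10] C.-S. Chang. *Performance Guarantees in Communication Networks*. Springer, 2000.

[11] S. Chhita, P. L. Ferrari, H. Spohn. Limit distributions for KPZ growth models with spatially homogeneous random initial conditions. arXiv:1611.06690.

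[12] F. Ciucu, S. Mehri. Poly-exp bounds in tandem queues. arXiv:2304.10162.

[13] I. Corwin, A. Hammond. Brownian Gibbs property for Airy line ensembles. *Invent. Math.* 195, 2014.

[14] D. Dauvergne, J. Ortmann, B. Virág. The directed landscape. *Acta Math.* 229, 2022.

[15] D. Denisov, V. Wachtel. Random walks in cones. *Ann. Probab.* 43, 2015.

[16] I. V. Denisov. A random walk and a Wiener process near a maximum. *Theory Probab. Appl.* 28, 1984.

[17] E. Emrah, C. Janjigian, T. Seppäläinen. Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique. *Probab. Math. Phys.* 4, 2023.

[18] P. L. Ferrari, H. Spohn. Scaling limit for the space-time covariance of the stationary totally asymmetric simple exclusion process. *Comm. Math. Phys.* 265, 2006.

[19] J.-P. Imhof. Density factorizations for Brownian motion, meander and the three-dimensional Bessel process, and applications. *J. Appl. Probab.* 21, 1984.

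[20] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.* 209, 2000.

[21] F. P. Kelly. *Reversibility and Stochastic Networks*. Wiley, 1979.

[22] K. Matetski, J. Quastel, D. Remenik. The KPZ fixed point. *Acta Math.* 227, 2021.

[23] J. Quastel, S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. *J. Amer. Math. Soc.* 36, 2023, and its Corrigendum.

[24] E. M. Rains. A mean identity for longest increasing subsequence problems. arXiv:math/0004082.

[25] S. R. S. Varadhan. Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. *Ann. Inst. H. Poincaré Probab. Statist.* 31, 1995.

## Appendix A: Proof of Lemma 4

We adapt the identity of Rains [24] and the argument of Emrah, Janjigian and Seppäläinen [17]. Let $g^{\beta,\kappa}$ start with $g_0(0)=0$ and with geometric parameters $\beta$ on $z\le0$ and $\kappa$ on $z>0$. Couple all these profiles monotonically, with common clocks. With $R(\kappa)=t\kappa-x\log(1-\kappa)$, we claim that
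$$\mathbb E\big[(\beta/\kappa)^{g_t^{\beta,\kappa}(x)}\big]=e^{R(\beta)-R(\kappa)} . \tag{11}$$
For $x\ge0$, Burke's theorem shows that $g_t(x)-g_0(x)$ is Poisson with mean $\kappa t$. It depends only on the queues to the right of $x$, so it is independent of $g_0(x)$, and (11) follows.

For $x<0$, change the parameter on $(x,0]$ from $\beta$ to $\kappa$. The density is $\big(\frac{1-\kappa}{1-\beta}\big)^x(\beta/\kappa)^{-g_0(x)}$, and Burke's theorem applies again.

Suppose that $Z_t(x)\le0$ for $g^{\kappa,\kappa}$. Raising the left parameter to $\beta=\kappa e^\varepsilon$ lowers $g_0$ on $z<0$, so a minimizer remains in $z\le0$. Raising the right parameter to $\kappa e^{2\varepsilon}$ then leaves the minimum unchanged. By Cauchy–Schwarz and (11),
$$\mathbb P(Z_t(x)\le0)\le\mathbb E\,e^{\frac\varepsilon2\big(g_t^{\beta,\kappa}(x)-g_t^{\beta,\kappa e^{2\varepsilon}}(x)\big)}\le e^{R(\kappa e^\varepsilon)-\frac12R(\kappa)-\frac12R(\kappa e^{2\varepsilon})}.$$
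For $|s-\log\rho|\le3\varepsilon$,
$$\frac{d^2}{ds^2}R(e^s)=\frac{e^s}{(1-e^s)^2}\big(x+vt+O(r)\big).$$
The probability is therefore at most $Ce^{-c(x+vt)/r}$ when $x+vt\ge0$.

Symmetrically, lower the right parameter to $\kappa e^{-\varepsilon}$, and compare the left parameters $\kappa$ and $\kappa e^{-2\varepsilon}$. This gives $\mathbb P(Z_t(x)\ge0)\le Ce^{c(x+vt)/r}$ when $x+vt\le0$. Translation invariance completes the proof. ∎

## Appendix B: Persistence in a Quadrant

Under $\mathbb P_0$, the walk $X$ with steps $\pm(\zeta_z-n_z,\zeta'_z-n_z)$ is centered, has exponential moments, and has correlation $1/2$. Let $\tau$ be the first step at which a coordinate is negative.

By Denisov and Wachtel [15, Theorem 1 and the example following it], for each lattice point $y$ of the nonnegative quadrant,
$$l^{3/4}\,\mathbb P_y(\tau>l)\to V(y),$$
where $V$ is finite and harmonic for the killed walk. The exponent is $\pi/(2\arccos(-1/2))=3/4$.

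Let $\mathcal F_K$ be the event that all variables in the first $w+1$ steps are at most $K$. It involves finitely many outcomes, so
$$l^{3/4}\mathbb P_0(\tau>l,\mathcal F_K)\to\mathbb E_0[V(X_{w+1});\tau>w+1,\mathcal F_K].$$
By harmonicity, the right side increases to $V(0)$ as $K\to\infty$. This is the estimate used for Lemma 5(b).

To prove (7), let $O^{(j)}$ be the oscillation over the steps $2^j,\dots,2^{j+1}-1$, for $2^j\le l$. Put $Y_j=\varepsilon(l/2^j)^{1/4}O^{(j)}$. Since $\sum_{i\ge0}2^{-i/4}<7$, we have $\varepsilon O_I\le7\max_jY_j$. Hence
$$e^{C_1\varepsilon O_I}\le e^{7C_1}+\sum_jY_j^4e^{7C_1Y_j}.$$

The coefficient of $O^{(j)}$ in $Y_j$ tends to zero uniformly, and its product with $2^{j/2}$ is at most $2(2^j/l)^{1/4}$. Doob's inequality and Cauchy–Schwarz therefore give $\mathbb E_0[Y_j^4e^{7C_1Y_j}]\le C2^j/l$.

The variable $Y_j$ is independent of survival during the first $2^j-1$ steps, an event of probability at most $C2^{-3j/4}$. The left side of (7) is thus at most
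$$Cl^{-3/4}+C\sum_{2^j\le l}\frac{2^{j/4}}l\le Cl^{-3/4}.\qquad∎$$

## Appendix C: Proof of Lemma 7

*Step 1: Insertions.* Consider one queue. Let $J_if(\eta,l)$ be the value of $f$ after inserting the through letter $i$ at position $l$. Here $l$ has law $\gamma(\cdot,|\eta|+1)$, and norms and inner products include the average over $l$. Define $J_j^c$ likewise for cross letters.

The form of $\mu$ gives, for every letter $i$ and every function $\psi$,
$$\mathbb E\sum_l\gamma(l,|\eta|)1_{\{\eta(l)=i\}}\psi(\eta,l)=\varrho_i\,\mathbb E\,\psi(\eta\text{ with }i\text{ inserted at }l,\ l), \tag{12}$$
with $\varrho_i^c$ in place of $\varrho_i$ for cross letters. In particular, the $J$'s are bounded.

Let $\bar U$ and $\bar U^c$ be the kernels which insert a through or a cross letter, with probabilities proportional to the loads. Let $\mu_n$ be the restriction of $\mu$ to words with $n$ through letters. Summing (12) over the letters gives
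$$\mu_{n+1}=\rho(1-\rho_c)\mu_n\bar U+\rho_c\,\mu_{n+1}\bar U^c,\qquad\mu_0=\mu(\emptyset)\delta_\emptyset+\rho_c\,\mu_0\bar U^c .$$
Define
$$H=(1-\rho_c)\sum_{k\ge0}\rho_c^k(\bar U^c)^k,\qquad A=\bar UH ,$$
with $H=1$ if there is no cross traffic. Iterating, we get $\mu_{n+1}=\rho\,\mu_nA$ and $\mu_0=(1-\rho)\delta_\emptyset H$. Thus $A$ is bounded, commutes with $\Pi$, and satisfies $\rho A^*1=1_{\{n>0\}}$.

*Step 2: The reference dynamics.* Define $\Lambda$ by
$$\langle f,\Lambda f\rangle=\rho\,\mathbb E\big[A|f|^2-|Af|^2\big]+\sum_j\varrho_j^c\|(J_j^c-1)f\|^2+\mathbb E\big[|f-\Pi f|^2;n=0\big].$$
The first term is the form of $1_{\{n>0\}}-\rho A^*A$. Under $\mathcal G_0$, therefore, a transfer from $x$ to $x+1$ occurs at rate $1_{\{n_x>0\}}$. It updates the two queues independently, by the kernels $\rho A^*$ and $A$.

The second term is the Dirichlet form of a reversible chain which inserts and deletes cross letters. The third is that of resampling at $n=0$. This proves (a) and (b). The identity for $\mathcal G_0$ in (c) follows by telescoping, since $\|A_{L+1}f\|=\|A_{-L}f\|$.

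Let $\eta^{(0)}$ have law $\mu\bar U$ or $\delta_\emptyset$, and let $\eta^{(k)}$ be obtained by $k$ successive applications of $\bar U^c$. Let $\mathsf k$ be an independent geometric($\rho_c$) variable. Young's convolution inequality, and the bounds $\mu\bar UH\le C\mu$ and $\delta_\emptyset H\le C\mu$, give
$$\mathbb E|f(\eta^{(\mathsf k)})-f(\eta^{(0)})|^2\le C\sum_k\rho_c^k\,\mathbb E|f(\eta^{(k+1)})-f(\eta^{(k)})|^2\le C\sum_j\|(J_j^c-1)f\|^2 . \tag{13}$$
Consequently
$$\langle f,\Lambda f\rangle\asymp\sum_i\|(J_i-A)f\|^2+\sum_j\|(J_j^c-1)f\|^2 . \tag{14}$$
The upper bound in (14) follows from (13). The lower bound follows by restricting the variance under $A$ to the event $\mathsf k=0$.

*Step 3: The true generator.* Let $q=-Q\mathbf 1$ be the vector of exit rates, so that $\varrho Q=-\rho\alpha$ and $\varrho q=\rho$. Let $U$ and $\check U$ insert a through letter with law $(\alpha_i)$ and $(\varrho_iq_i/\rho)$, respectively. Set $\check U_{-L}=1$ and $U_{L+1}=\omega$. By (12), the through jobs contribute
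$$-\rho+\rho\sum_{x=-L}^L\check U_x^*U_{x+1}+\sum_{\text{queues}}\sum_{i,j}\varrho_iQ_{ij}J_i^*J_j$$
to $\mathcal G$.

Put $V=U-A$ and $\check V=\check U-A$, both zero at the two ends. At each queue,
$$\sum_{i,j}\varrho_iQ_{ij}J_i^*J_j=\sum_{i,j}\varrho_iQ_{ij}(J_i-A)^*(J_j-A)-\rho\,(A^*A+A^*V+\check V^*A).$$
The same expansion, with 1 in place of $A$, handles the cross jobs. Summing by parts, we obtain
$$\mathcal G=\rho\sum_x\big(A_x^*D_x+\check V_x^*D_x-D_x^*V_{x+1}+\check V_x^*V_{x+1}\big)+\sum_{\text{queues}}\mathcal R,$$
where
$$\mathcal R=\sum_{i,j}\varrho_iQ_{ij}(J_i-A)^*(J_j-A)+\sum_{i,j}\varrho^c_iQ^c_{ij}(J^c_i-1)^*(J^c_j-1).$$
By (14), each of $V$, $\check V$, $J_i-A$ and $J_j^c-1$ equals a bounded single-queue operator times $\Lambda^{1/2}$. Hence $\mathcal G-\mathcal G_0=\nabla^*\Theta\nabla$ with $\Theta$ local.

*Step 4: Coercivity.* The quantity $-\operatorname{Re}\langle f,\mathcal Gf\rangle$ is half the stationary rate at which squared increments of $f$ accumulate. By (12), each transition is a step of one added job in a background of law $\mu$.

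A through job in any phase at $x$ can reach any phase at $x+1$ in a bounded number of steps. A cross job can leave in a bounded number of steps. With $J_{-L,i}=1$ and $J_{L+1,i}=\omega$, it follows that
$$-\operatorname{Re}\langle f,\mathcal Gf\rangle\ge c\sum_x\sum_{i,j}\|J_{x,i}f-J_{x+1,j}f\|^2+c\sum_{\text{queues}}\sum_j\|(J^c_j-1)f\|^2 ,$$
where the insertion positions at $x$ and $x+1$ are independent.

By Jensen's inequality, the right side controls $\sum_x\|(\bar U_{x+1}-\bar U_x)f\|^2$ and $\sum_{x,i}\|(J_{x,i}-\bar U_x)f\|^2$. By (13), it also controls $\sum_x\|(A_x-\bar U_x)f\|^2$. Together with (14), this gives $-\operatorname{Re}\langle f,\mathcal Gf\rangle\ge c\|\nabla f\|^2$. ∎
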